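\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

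\title[Tame counterexamples to the monodromy conjecture]{Tame counterexamples to the monodromy conjecture in positive characteristic and an application to $p$-adic Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the monodromy conjecture is false in every characteristic $p\ge7$, even in the absence of wild ramification. We give an explicit isolated surface singularity, resolved by three weighted blow-ups with all weights and multiplicities prime to $p$, whose Igusa and motivic zeta functions have a pole that corresponds to no monodromy eigenvalue. The volume computation is uniform in the local field and allows arbitrary ramification. As an application, we construct cohomologically tame Calabi--Yau hypersurfaces over $p$-adic fields which do not have the global monodromy property of Halle and Nicaise.
\end{abstract}

\maketitle

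\section{Introduction}

An integral over a non-Archimedean local field which depends on an integer parameter $j$ typically behaves, for large $j$, like a finite sum of terms $c\,j^aq^{bj}$, where $q$ is the size of the residue field. Cluckers, Gordon and Halupczok \cite{CGH} derive from such expansions a theory of bounds and limits which is uniform in all local fields of characteristic zero or of large characteristic. The exponents $b$ are rational numbers, but the general theory does not identify them. For the volume of the set where a polynomial $f$ has valuation $j$, Igusa's monodromy conjecture predicts that $\exp(2\pi ib)$ is an eigenvalue of the local monodromy of $f$; see \cite{Denef}, and \cite{DL} for the motivic version.

The conjecture is usually stated for a polynomial over a number field and for almost all primes. By the transfer principles \cite{CL}, it is then equally a statement about the fields $\F_q(\!(t)\!)$ of large characteristic $p$. Some restriction on $p$ is needed: the cusp $y^2-x^p$ gives the pole $-\frac12-\frac1p$, whereas eigenvalues of tame monodromy have order prime to $p$. The classical formulas for the zeta function and for the monodromy require only a resolution whose multiplicities are prime to $p$. It is thus natural to ask whether the conjecture holds under this hypothesis alone, as one would expect if it had a proof by the combinatorics and the $\ell$-adic cohomology of a resolution. We show that it does not.

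There is also a global form of the conjecture, due to Halle and Nicaise \cite{HN2}. It concerns a Calabi--Yau variety over a discretely valued field, and compares its volumes over the tamely ramified extensions with the action of inertia on its cohomology. They proved it for tamely ramified abelian varieties in every residue characteristic \cite{HN1}, and for varieties with an equivariant Kulikov model in residue characteristic zero \cite{HN3}. In Section~\ref{sec:app} we show that it fails for certain smooth projective hypersurfaces over $p$-adic fields, with tamely ramified cohomology.

Our examples depend on $p$. They do not decide the monodromy conjecture for polynomials over number fields, nor the question of Halle and Nicaise in residue characteristic zero. They do show that a proof of either must use something which fails in tame positive characteristic.

In characteristic zero, the conjecture is known for plane curves \cite{Loeser} and, in various forms, for superisolated, non-degenerate and L\^e--Yomdin surface singularities \cite{ACLM,BoV,AGGL}. For recent progress see \cite{BaV,Esterov,NY}. The work closest in spirit to ours is that of Rodrigues \cite{Rodrigues} and N\'emethi--Veys \cite{NV}; see also \cite{FV}. It shows that the conjecture can fail on a singular ambient surface, or for an unsuitable differential form. We produce this known effect inside a smooth ambient space with its standard form, as explained in Remark~\ref{rem:idea}. The tools are standard: A'Campo's formula for weighted blow-ups, as in \cite{MM}, and integration of non-degenerate polynomials, as in \cite{DH}.

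\medskip

The paper is organized as follows. The rest of this section contains the definitions and the main theorem. Section~\ref{sec:mon} shows that a certain eigenvalue is missing, and Section~\ref{sec:vol} shows that the corresponding pole is present. Section~\ref{sec:app} treats Calabi--Yau varieties. The appendix explains why terms of high order may be added to our equations.

\subsection{Summary of the results}

The statements marked $^\star$ contain the computations. The others are deduced from them.

\smallskip
\noindent
\begin{tabular}{@{}ll}
Failure of the monodromy conjecture & Theorem~\ref{thm:main}\\
A tame resolution & Proposition~\ref{prop:res}$^\star$\\
The missing eigenvalue & Theorem~\ref{thm:mon}$^\star$\\
Uniformity of the volumes in the field & Proposition~\ref{prop:unif}$^\star$\\
Asymptotics of the volumes & Theorem~\ref{thm:asy}$^\star$\\
Failure of the global monodromy property & Theorem~\ref{thm:CY}
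\end{tabular}

\subsection{Basic definitions: zeta functions, monodromy and tameness}

We fix a prime $p\ge7$ and a prime $\ell\ne p$.

\begin{notn}[Local fields]
For a non-Archimedean local field $F$ of residue characteristic $p$, we write $\cO$ for the valuation ring, $\fm$ for its maximal ideal, and $k$ for the residue field, of cardinality $q$. The valuation $\ord$ has value group $\Z$, we put $|x|=q^{-\ord x}$, and the Haar measure gives $\cO$ volume $1$. The notation $\fm^n$ always means a Cartesian power.
\end{notn}

\begin{defn}[Zeta functions]
Let $f\in\F_p[x,y,z]$ vanish at the origin and let $F=\F_q(\!(t)\!)$. The local Igusa zeta function is
\[
Z_q(T)=\sum_{j\ge1}\Vol\{\xi\in\fm^3\mid \ord f(\xi)=j\}\,T^j=\int_{\fm^3}|f|^s,\qquad T=q^{-s}.
\]
For a field $k$, let $\cM_k$ be the Grothendieck ring of $k$-varieties with $\LL=[\A^1]$ inverted. The local motivic zeta function is $\sum_j[\mathcal L_j]\LL^{-3j}T^j$, where $\mathcal L_j$ is the variety of $j$-jets at the origin along which $f$ has order $j$. Counting $\F_q$-points turns it into $q^3Z_q(T)$.
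\end{defn}

\begin{defn}[Motivic poles]\label{def:pole}
Let $k$ be finite and $Z\in\cM_k[[T]]$. We say that $s_0\in\Q$ is a \emph{pole} of $Z$ if the following holds: whenever $Z\cdot\prod_i(1-\LL^{a_i}T^{b_i})$ is a polynomial over $\cM_{\bar k}$, with $a_i\in\Z$ and $b_i\in\Z_{>0}$, one has $a_i/b_i=s_0$ for some $i$.
\end{defn}

\begin{defn}[Monodromy]
Let $S$ be a strictly henselian discrete valuation ring of residue characteristic $p$, let $\cX$ be an $S$-scheme of finite type, and let $P$ be a closed point of its special fiber. The inertia group acts on the stalks $\Psi^i_P$ of the nearby cycles $R^i\Psi\Ql$. The monodromy at $P$ is \emph{tame} if this action factors through the tame inertia group $I^t=\varprojlim_{p\nmid d}\mu_d$. The \emph{monodromy eigenvalues} at $P$ are then the eigenvalues of a topological generator of $I^t$. For a polynomial $f$ over $\F_p$, we apply this to the scheme $f=t$ over the strict henselization of $\F_p[t]_{(t)}$.
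\end{defn}

The monodromy conjecture predicts in particular the following. If the real part of a pole of $Z_q(q^{-s})$ has denominator $d$ in lowest terms, then at some point of $f^{-1}(0)$ there is a monodromy eigenvalue of order $d$.

\begin{defn}[Tame resolutions]
Let $x_1,x_2,x_3$ be regular parameters of a regular local ring $R$, and let $a_1,a_2,a_3$ be positive integers prime to $p$. The \emph{weighted blow-up} is the quotient stack of
\[
\Spec R[s,x_1',x_2',x_3']/(x_i-s^{a_i}x_i')_i\ \setminus\ \{x_1'=x_2'=x_3'=0\}
\]
by $\Gm$, acting with weights $(-1,a_1,a_2,a_3)$. It is a regular Deligne--Mumford stack, proper over $R$, with \'etale charts $x_i'=1$ and exceptional divisor $s=0$. A \emph{tame resolution} of $f\in R$ is a sequence of such blow-ups at closed points, after which the divisor of $f$ has strict normal crossings and all multiplicities prime to $p$.
\end{defn}

\subsection{The counterexample}

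For the whole paper, fix a power $Q\ge23$ of $p$, put $N=Q+2$, and let
\begin{equation}\label{eq:f}
\begin{gathered}
f=g^2+h+z^{N+1}\in\Z[x,y,z],\\
g=y^2-x^5,\qquad h=(z^2-x)\bigl(z^Q+x^{(Q-5)/2}y\bigr).
\end{gathered}
\end{equation}
The integer $N$ is odd. Since $N\equiv2\bmod p$, none of $N-1$, $N$, $N+1$ and $N-20$ is divisible by $p$. The number
\[
\sigma=\frac12-\frac2N=\frac{N-4}{2N}
\]
has denominator exactly $2N$.

\begin{thm}[Failure of the monodromy conjecture]\label{thm:main}
Consider $f$ as a polynomial over $\F_p$.
\begin{enumerate}
\item At the origin, $f$ has an isolated singularity, a tame resolution, and tame monodromy.
\item No monodromy eigenvalue at the origin has order $2N$.
\item For every power $q$ of $p$, the rational function $Z_q(q^{-s})$ has a pole of real part $-\sigma$. Moreover, $-\sigma$ is a pole of the local motivic zeta function.
\item By adding terms of high order to $f$, one obtains $\tilde f\in\F_p[x,y,z]$ such that $\int_{\cO^3}|\tilde f|^s$ has a pole of real part $-\sigma$ over every $\F_q(\!(t)\!)$, while at every point of $\tilde f^{-1}(0)$ the monodromy is tame and has no eigenvalue of order $2N$.
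\end{enumerate}
\end{thm}

\begin{rem}\label{rem:idea}
The polynomial is built as follows. The surface $g=0$ is homeomorphic to a plane, through $(w,z)\mapsto(w^2,w^5,z)$, and its residue form is a constant times $w^{-4}dw\wedge dz$. In characteristic $p$, the function $h$ restricts to $(z-w)(z+w)^{Q+1}$. Cohomology thus sees two lines crossing normally, whose intersection point contributes no new eigenvalue. The integral also sees the line $w=0$, and the three lines produce a pole at $2/N$. The square $g^2$ shifts this pole by $-1/2$, and the term $z^{N+1}$ makes the singularity isolated.

For distinct nonzero $\kappa_1,\kappa_2$, the product $(z+\kappa_1w)^a(z+\kappa_2w)^b$ is a polynomial in $z,w^2,w^5$ only if $a\kappa_1+b\kappa_2=a\kappa_1^3+b\kappa_2^3=0$. This forces $a=b$ in the ground field. In characteristic zero, the pole $2/(a+b)=1/a$ is then explained by the monodromy along the two lines. In characteristic $p$ one only gets a congruence.
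\end{rem}

To pass from point counts to motivic series we use the following lemma. The degree of a rational function is the larger of the degrees of its numerator and denominator.

\begin{lem}\label{lem:mot}
Let $k$ be finite, let $k_n$ be its extension of degree $n!$, and let $Z\in\cM_k[[T]]$. Suppose that for infinitely many $n$, counting $k_n$-points turns $Z$ into a rational function $Z_n$ of degree bounded independently of $n$, with a pole of absolute value $(\#k_n)^{-s_0}$. Then $s_0$ is a pole of $Z$.
\end{lem}

\begin{proof}
Let $P=\prod_i(1-\LL^{a_i}T^{b_i})$, and suppose that $PZ$ is a polynomial of degree at most $d$ over $\cM_{\bar k}=\varinjlim\cM_{k_n}$. For any fixed $d'$ and all large $n$, the coefficients of its specialization $P_nZ_n$ vanish in degrees $d+1,\dots,d'$. These rational functions have bounded degree. So if $d'$ is large enough, $P_nZ_n$ is a polynomial, and every pole of $Z_n$ is a root of $P_n$.
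\end{proof}

The results of the next two sections imply the theorem as follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (1) and (2) are contained in Proposition~\ref{prop:res} and Theorem~\ref{thm:mon}. By Proposition~\ref{prop:unif}, the series $Z_q(T)=\sum a_jT^j$ is rational of bounded degree, and by Theorem~\ref{thm:asy} it has a pole on the circle $|T|=q^\sigma$. With Lemma~\ref{lem:mot}, this gives (3).

By Poonen's Bertini theorem \cite[Theorem~1.2]{Poonen}, there is a polynomial over $\F_p$ with any prescribed finite jet at the origin whose zero set is smooth elsewhere. Take such an $\tilde f$ which agrees with $f$ to high order. Lemma~\ref{lem:det}, applied to $f-t$, shows that $f$ and $\tilde f$ have the same monodromy at the origin. Reducing that lemma modulo $t$ shows that they have the same local zeta function. At the other zeros of $\tilde f$ the monodromy is trivial, and the other residue classes only contribute poles of real part $-1$. This gives (4).
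\end{proof}

\section{Resolution and monodromy}\label{sec:mon}

\subsection{Results about resolution and monodromy}

We treat equal and mixed characteristic together. Let $k$ be a finite field of characteristic $p$ or its algebraic closure. Let $S$ be either the henselization of $k[t]_{(t)}$, with $\varpi=t$, or the ring of Witt vectors $W(k)$, with $\varpi=p$. Put
\[
\cX=\{f=\varpi\}\subset\A^3_S.
\]
At the origin $0$ of the special fiber, $\cX$ is regular with parameters $x,y,z$. In its local ring we have either $p=0$ or $p=f$.

\begin{prop}[Resolution]\label{prop:res}
The element $f\in\cO_{\cX,0}$ has a tame resolution by three weighted blow-ups, with exceptional multiplicities
\[
N_1=20N,\qquad N_2=2N^2,\qquad N_3=2N(N^2-1).
\]
The origin is an isolated point of the non-smooth locus of $\cX\to\Spec S$.
\end{prop}

\begin{thm}[The missing eigenvalue]\label{thm:mon}
Let $k$ be algebraically closed. The monodromy of $\cX$ at $0$ is tame and has no eigenvalue of order $2N$.
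\end{thm}

\subsection{Proof of Proposition~\ref{prop:res}}

We write $E_i$ for the $i$-th exceptional divisor and $f_i$ for the initial form of $f$ with respect to the $i$-th system of weights. The centers will be defined over $\F_p$, so we may compute over $\bar k$.

\emph{First blow-up.} Give $(x,y,z)$ the weights $(2N,5N,20)$. The monomials of $h+z^{N+1}$ other than $z^N$ have weights $22N-40$, $NQ+40$, $N^2$ and $20N+20$. These all exceed $20N$, so
\[
f_1=g^2+z^N.
\]
Away from the origin, the surface $f_1=0$ is singular only along $g=z=0$. This is a single point $P_1$ of $E_1$, with stabilizer $\mu_N$. At all other points of $E_1$, the divisor of $f$ has normal crossings.

The chart $x'=1$ has parameters $(s,z_1,u)$ at $P_1$, where
\[
w=s^N,\qquad x=w^2,\qquad y=w^5(1+u),\qquad z=s^{20}z_1.
\]
The stabilizer acts faithfully on $s$ and fixes $w,z,u$. We have
\begin{equation}\label{eq:chart2}
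f=w^{20}u^2(2+u)^2+(z^2-w^2)(z^Q+w^Q+w^Qu)+z^{N+1}.
\end{equation}

\emph{Second blow-up.} Give $(s,z_1,u)$ the weights $(2,\,2(N-20),\,N(N-20))$. Then $w$ and $z$ have weight $2N$. As initial forms have coefficients in $k$,
\begin{align*}
f_2&=4w^{20}u^2+(z-w)(z+w)^{N-1}\\
&=s^{20N}\bigl(4u^2+(z_1-s^{N-20})(z_1+s^{N-20})^{N-1}\bigr),
\end{align*}
which has weight $2N^2$. The last factor restricts to the reduced form $4u^2+z_1^N$ on $s=0$, so its zero curve in $E_2$ is transversal to $E_1$. Where $s\ne0$, this curve is singular only at $u=z_1+s^{N-20}=0$. This is a single point $P_2$, with stabilizer $\mu_{2N}$.

The chart $s'=1$ has parameters $(r,v,u_2)$ at $P_2$, where
\[
s=r^2,\qquad w=r^{2N},\qquad z=w(v-1),\qquad u=r^{N(N-20)}u_2.
\]
The stabilizer acts faithfully on $r$ and fixes $w,v,u$. We have
\begin{equation}\label{eq:chart3}
\begin{split}
f={}&w^{20}u^2(2+u)^2+w^Nv(v-2)\bigl((v-1)^Q+1+u\bigr)\\
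&+w^{N+1}(v-1)^{N+1}.
\end{split}
\end{equation}

\emph{Third blow-up.} Give $(r,v,u_2)$ the weights $(N-1,\,2N,\,N(N-1))$. We have $(v-1)^Q+1\equiv v^Q\bmod p$. Both $p$ and $u$ are divisible by $r^{N(N-20)}$, and $N(N-20)>2N$. Hence
\[
f_3=r^{2N^2}\bigl(4u_2^2-2v^{N-1}+r^{2N}\bigr),
\]
which has weight $N_3$. The last factor defines a smooth curve in $E_3$, transversal to $r=0$. So the resolution is complete, and all weights and multiplicities are prime to $p$.

The strict transform of $f=0$ is regular near the exceptional locus, so the special fiber of $\cX$ has an isolated singularity at $0$. Near $0$ the generic fiber is smooth. In mixed characteristic this holds because it is regular. In equal characteristic it holds because $f$ is locally a unit times a monomial with exponents prime to $p$, so that $df\neq0$ where $f\ne0$.
\qed

\subsection{Proof of Theorem~\ref{thm:mon}}

We use two standard facts.

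(a) Consider a regular $S$-scheme whose special fiber has strict normal crossings and multiplicities prime to $p$. Then the nearby cycles are tame. On a stratum where exactly $c$ components meet, $R^j\Psi$ is, equivariantly, a direct sum of $\binom{c-1}{j}$ copies of $R^0\Psi(-j)$. If $c=1$ and $\varpi=s^d\varepsilon$ with $\varepsilon$ a unit, then $R^0\Psi$ is the direct image of $\Ql$ from the \'etale cover $\tau^d\varepsilon=1$, on which $I^t$ acts through $\mu_d$. See \cite[Expos\'e~I, \S3]{SGA7} and \cite{Nakayama}.

(b) At an isolated non-smooth point of a flat local complete intersection of relative dimension $n$, the vanishing cycles are concentrated in degree $n$ \cite[Corollary~2.10]{Illusie}.

Fact (a) is \'etale local, so it applies to our resolution. By proper base change, the monodromy at $0$ is tame. Let $\chi$ be a character of $I^t$ of order $2N$. By (b), it suffices to show that $\chi$ has multiplicity zero in $\sum_j(-1)^j[\Psi^j_0]$.

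By (a), the strata with $c\ge2$ contribute zero to this sum. For the open stratum of $E_i$, we use the $\Gm$-action to set $\tau=1$. The cover then becomes
\[
M_i=\{f_i=1\}/\Gamma_i,\qquad \Gamma_1=1,\quad\Gamma_2=\mu_N,\quad\Gamma_3=\mu_{2N},
\]
and $\mu_{N_i}$ acts on it with the weights of the $i$-th blow-up. For a variety $M$ with an action of a finite quotient of $I^t$, let $m(M)$ be the multiplicity of $\chi$ in $\sum_j(-1)^j[H^j_c(M,\Ql)]$. We must prove
\begin{equation}\label{eq:sum}
m(M_1)+m(M_2)+m(M_3)=0.
\end{equation}
Let $C$ be the curve $U^2+z^N=1$, on which $\mu_{2N}$ acts with weights $(N,2)$.

The element $-1\in\mu_{20N}$ lies in the kernel of $\chi$ and acts on $M_1$ by $y\mapsto-y$. The quotient by it has coordinates $x$, $U=g$ and $z$, and equals $\A^1\times C$. Hence $m(M_1)=m(C)$.

On $\{f_2=1\}$ we have $s\ne0$, and the invariants $w$, $z$ and $U=2w^{10}u$ give
\[
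M_2=\overline M\setminus\{w=0\},\qquad \overline M=\{U^2+(z-w)(z+w)^{N-1}=1\}.
\]
Here $I^t$ acts through $\mu_{2N}$, with weights $(N,2,2)$ on $(U,w,z)$. The part of $\overline M$ where $z+w\ne0$ is $\A^1\times\Gm$ with a diagonal action, which is trivial on cohomology. The rest is $\{\pm1\}\times\A^1$, which gives only characters of order at most $2$. So $m(\overline M)=0$. The locus $w=0$ in $\overline M$ is $C$, and hence $m(M_2)=-m(C)$.

On $\{f_3=1\}$ we have $r\ne0$, and $M_3$ has the coordinates $r^{2N}$, $v$ and $r^{N^2}u_2$. Their weights are all divisible by $N$. So $I^t$ acts through a group of order $N_3/N=2(N^2-1)$, which is prime to $N$. Hence $m(M_3)=0$, and \eqref{eq:sum} follows.
\qed

\section{Volumes and poles}\label{sec:vol}

\subsection{Results about volumes and poles}

For a local field $F$ of residue characteristic $p$, let $\nu_F$ be the image under $f$ of the Haar measure on $\fm^3$. For a finite field $k$ of characteristic $p$, put $F=k(\!(t)\!)$ and
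\[
a_j=\nu_F(\{\ord=j\}),\qquad b_j=\nu_F\bigl(t^j(1+\fm)\bigr).
\]

\begin{prop}[Uniformity]\label{prop:unif}\leavevmode
\begin{enumerate}
\item The series $\sum a_jT^j$ and $\sum b_jT^j$ are rational, of degree bounded independently of $k$.
\item Let $F$ be any local field with residue field $k$ and uniformizer $\pi$, and let $j\le\ord p$. Then $\nu_F(\{\ord=j\})=a_j$, and the restriction of $\nu_F$ to $\pi^j(1+\fm)$ is the uniform measure of mass $b_j$.
\end{enumerate}
\end{prop}

Put $\sigma_-=\frac7{20}+\frac1N$ and $\sigma_+=\frac12-\frac2{N+1}$. Since $N>20$, we have $\sigma_-<\sigma<\sigma_+<\frac12$.

\begin{thm}[Asymptotics]\label{thm:asy}
For each finite field $k$ of characteristic $p$, there are sequences $A_-,B_-$ of period $20N$ and $A,B$ of period $2N$ such that
\begin{align*}
a_j&=A_-(j)q^{-\sigma_-j}+A(j)q^{-\sigma j}+O(q^{-\sigma_+j}),\\
b_j&=B_-(j)q^{-\sigma_-j}+B(j)q^{-\sigma j}+O(q^{-\sigma_+j}).
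\end{align*}
The sequence $A$ is not identically zero.
\end{thm}

\subsection{Proof of Proposition~\ref{prop:unif}}

A \emph{box} is a set $\cB=\prod_{i=1}^3c_i(1+\fm)$ with all $c_i\in\fm\setminus\{0\}$. For a polynomial $P(\xi_1,\xi_2,\xi_3)$, let $\|P\|$ be the largest absolute value of one of its terms on $\cB$. We call $P\neq0$ \emph{regular} on $\cB$ if $|\xi_i\,\partial P/\partial\xi_i|=\|P\|$ on $\cB$ for some $i$.

\begin{lem}\label{lem:box}
Suppose that $P$ is regular on $\cB$ and that $\|P'-P\|<\|P\|$. Then $P'$ sends the Haar measure on $\cB$ to a uniform measure on the ball $\{b\mid|b-P(c)|<\|P\|\}$. In particular, $P$ and $P'$ give the same image measure.
\end{lem}

\begin{proof}
Substitute $\xi_j=c_j(1+\eta_j)$ in $P'-P(c)$ and divide by an element of absolute value $\|P\|$. The result has coefficients in $\cO$, constant term in $\fm$, and a unit as coefficient of $\eta_i$. For fixed values of the other $\eta_j$ in $\fm$, it is an isometric bijection $\fm\to\fm$ by Hensel's lemma.
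\end{proof}

Let $\Omega\subset\fm^3$ be the set where $|g|<|x|^5$. The formulas $x=w^2$, $y=w^5(1+u)$ identify $\Omega$ with the set of $(w,u,z)\in\fm^3$ with $w\ne0$, and the measure becomes $|w|^6\,dw\,du\,dz$. Put $U=2w^{10}u$. We divide $\fm^3$ into three regions
\[
\Omega_1=\fm^3\setminus\Omega,\quad \Omega_2=\Omega\cap\{|z+w|\ge|w|\},\quad\Omega_3=\Omega\cap\{|z+w|<|w|\},
\]
with coordinates $(x,y,z)$, $(w,u,z)$ and $(w,u,v)$ respectively, where $z=w(v-1)$. Up to a null set, each region is a disjoint union of boxes in its coordinates, and the measure is uniform on each box. Define
\begin{align*}
\Phi_1&=g^2+z^N,\\
\Phi_2&=U^2+(z^2-w^2)(z^Q+w^Q),\\
\Phi_3&=U^2-2w^Nv^{N-1}+w^{N+1}.
\end{align*}

\begin{lem}\label{lem:models}
On each box in $\Omega_i$, the polynomial $\Phi_i$ is regular. If $\|\Phi_i\|\ge|p|$, then $\|f-\Phi_i\|<\|\Phi_i\|$. Otherwise $\|f\|<|p|$.
\end{lem}

\begin{proof}
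Write $\rho=\|\Phi_i\|<1$.

Let $i=1$. If $|z|^N=\rho$, regularity is given by $z\partial_z$. Otherwise $|g|^2=\max(|y|^4,|x|^{10})=\rho$, and we use $y\partial_y\Phi_1=4y^2g$ or $x\partial_x\Phi_1=-10x^5g$. Every monomial $x^\alpha y^\beta z^\gamma$ of $f-\Phi_1$ satisfies $\frac\alpha{10}+\frac\beta4+\frac\gamma N>1$, so its absolute value is less than $\rho$.

Let $i=2$. If $|U|^2=\rho$, use $u\partial_u$. Otherwise $\rho=\max(|z|,|w|)^N$, and $|z+w|=\max(|z|,|w|)$. Modulo $p$, the operators $z\partial_z$ and $w\partial_w$ send $\Phi_2-U^2$ to $2z^2(z+w)^Q$ and $-2w^2(z+w)^Q$. One of these has absolute value $\rho$, which gives regularity. The bound $\|f-\Phi_2\|<\rho$ is visible from \eqref{eq:chart2}.

Let $i=3$. Use $u\partial_u$ if $|U|^2=\rho$. If not, use $v\partial_v$ if $|w^Nv^{N-1}|=\rho$, and $w\partial_w$ in the remaining case. By \eqref{eq:chart3}, every term of $f-\Phi_3$ is a multiple of one of
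\[
U^2u,\qquad w^Nv^N,\qquad w^{N+1}v,\qquad w^Nu,\qquad pw^N.
\]
The first three have absolute value less than $\rho$. So does the fourth, because $N>21$ and
\[
|w^Nu|=|U|\,|w|^{N-10}\le\rho^{\frac12+\frac{N-10}{N+1}}.
\]
The last one is zero or has absolute value less than $|p|$.
\end{proof}

We can now prove Proposition~\ref{prop:unif}. A box in $\Omega_i$ is determined by the valuations $\mathbf n\in\Z_{>0}^3$ and the angular components $\bar c\in(k^\times)^3$ of its coordinates. Which pairs $(\mathbf n,\bar c)$ occur depends only on $k$. The mass of the box is $q^{-L(\mathbf n)}$ for an affine function $L$, and $\|\Phi_i\|=q^{-l(\mathbf n)}$ for a piecewise linear function $l$.

If $l(\mathbf n)\le\ord p$, then by the two lemmas $f$ spreads this mass uniformly over the ball $\pi^{l(\mathbf n)}(\gamma+\fm)$, where $\gamma$ lifts the value at $\bar c$ of the initial form of $\Phi_i$. If $l(\mathbf n)>\ord p$, the box contributes nothing in valuations $j\le\ord p$, either for $F$ or for $k(\!(t)\!)$. This proves (2).

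For (1), cut $\Z_{>0}^3$ into finitely many rational cones, independent of $k$, on each of which $l$ is linear and both the initial form and the set of admissible $\bar c$ are fixed. A box with $\gamma\in\fm$ contributes $q^{-L}T^l\frac{(q-1)T}{q-T}$ to the first series and $q^{-L}T^l\frac{T}{q-T}$ to the second. Any other box contributes $q^{-L}T^l$ or $0$. The sum of $q^{-L}T^l$ over a cone is a fixed rational function of $q$ and $T$. So both series are linear combinations of finitely many fixed rational functions of $q$ and $T$.
\qed

\subsection{Proof of Theorem~\ref{thm:asy}}

Now $F=k(\!(t)\!)$. Write $[P]_W$ for the image under $P$ of our measure on $W$. By Lemma~\ref{lem:box}, we have $[\Phi_1]_\Omega=[U^2+z^N]_\Omega$ and $[\Phi_2]_{\Omega_3}=[U^2-2w^Nv^{N-1}]_{\Omega_3}$. With Lemma~\ref{lem:models}, this gives $\nu_F=\nu_1+\nu_2+\nu_3$, where
\begin{align*}
\nu_1&=[\Phi_1]_{\fm^3},\\
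\nu_2&=[\Phi_2]_\Omega-[U^2+z^N]_\Omega,\\
\nu_3&=[\Phi_3]_{\Omega_3}-[U^2-2w^Nv^{N-1}]_{\Omega_3}.
\end{align*}
We show that these three signed measures give the three terms of the theorem.

We use two elementary observations. First, for any $c\in F$,
\begin{equation}\label{eq:square}
\Vol\{U\in F\mid\ord(U^2+c)\ge j\}\le2q^{-j/2}.
\end{equation}
Second, let $\nu^0$ be a finite signed measure on $\cO$ whose total variation on $t^j\cO$ is $O(q^{-j/2})$, and let
\begin{equation}\label{eq:scale}
\nu=\sum_{n\ge0}q^{-\alpha n}\,(t^{\beta n})_*\nu^0,\qquad 0<\alpha/\beta<1/2,
\end{equation}
where $(t^{\beta n})_*$ is the image under multiplication by $t^{\beta n}$. Then $\nu(\{\ord=j\})$ and $\nu(t^j(1+\fm))$ have the form $C(j)q^{-\alpha j/\beta}+O(q^{-j/2})$ with $C$ of period $\beta$. Indeed, extending the sum to all $n\in\Z$ gives the main term, and changes the value by $O(q^{-j/2})$.

\emph{The measure $\nu_1$.} The dilation $\delta=(t^{2N},t^{5N},t^{20})$ multiplies $\Phi_1$ by $t^{20N}$. So $\nu_1$ has the form \eqref{eq:scale}, with $(\alpha,\beta)=(7N+20,20N)$ and $\nu^0=[\Phi_1]_\Delta$ for $\Delta=\fm^3\setminus\delta(\fm^3)$. Near each point of the compact set $\Delta$, either $\Phi_1$ is a submersion or $(g,z)$ is part of a coordinate system. Thus \eqref{eq:square} gives the bound required of $\nu^0$, and we obtain $A_-$ and $B_-$.

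\emph{The measure $\nu_3$.} By Lemma~\ref{lem:box}, the boxes with $|U|^2>|w|^{N+1}$ cancel. The measure on $\Omega_3$ is $|w|^{-3}dU\,dw\,dv$. Summing over $n=\ord w$ and using \eqref{eq:square}, we find that the total variation of $\nu_3$ on $t^j\cO$ is at most
\[
4\sum_{n\ge1}q^{2n}\min\bigl(q^{-j/2},\,q^{-n(N+1)/2}\bigr)=O(q^{-\sigma_+j}).
\]

\emph{The measure $\nu_2$.} By Lemma~\ref{lem:box}, the boxes with $|z|>|w|$ or $|U|^2>|w|^N$ cancel. We may therefore replace $\Omega$ by its subset
\[
W=\{(U,w,z)\mid0<|w|<1,\ |z|\le|w|,\ |U|^2\le|w|^N\},
\]
with measure $|w|^{-4}dU\,dw\,dz$. The dilation $(t^N,t^2,t^2)$ multiplies this measure by $q^{-(N-4)}$ and both polynomials by $t^{2N}$. So $\nu_2$ has the form \eqref{eq:scale}, with $(\alpha,\beta)=(N-4,2N)$ and with $\nu^0$ coming from $\ord w\in\{1,2\}$. The bound on $\nu^0$ follows from \eqref{eq:square}, and we obtain $A$ and $B$.

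\emph{Non-vanishing.} For a finite signed measure $\nu$, put
\[
\Lambda_j(\nu)=\nu(\{\ord>j\})-\frac1{q-1}\,\nu(\{\ord=j\}).
\]
If $A$ were zero, we would have $\Lambda_j(\nu_2)=O(q^{-j/2})$. Let $\psi$ be an additive character which is trivial on $\fm$ and nontrivial on $\cO$. Then $\Lambda_j(\nu)$ is the average of $\int\psi(\lambda b)\,d\nu(b)$ over all $\lambda$ with $\ord\lambda=-j$.

Let $j$ be an odd multiple of $N$, and consider the part of $W$ where $\ord w=n$. If $Nn>j$, both integrands equal $1$ and they cancel. If $Nn\le j$, then
\[
\int_{|U|^2\le|w|^N}\psi(\lambda U^2)\,dU=q^{-(j+1)/2}.
\]
Indeed, the integrand is $1$ for $\ord U\ge(j+1)/2$, and its integral over each larger sphere is zero. Substituting $z=w\zeta$, with $\zeta\in\cO$, we get
\begin{equation}\label{eq:Lambda}
\Lambda_j(\nu_2)=q^{-(j+1)/2}(1-q^{-1})\sum_{n=1}^{j/N}q^{2n}D_{j-Nn},
\end{equation}
where
\[
D_i=\Lambda_i\bigl([(\zeta-1)(\zeta+1)^{N-1}]_\cO\bigr)-\Lambda_i\bigl([\zeta^N]_\cO\bigr).
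\]
For $i\ge0$, the number $\Lambda_i([\zeta^d]_\cO)$ is zero if $d$ divides $i$, and positive otherwise. Only multiples $i$ of $N$ occur in \eqref{eq:Lambda}, so the second term of $D_i$ vanishes. For $i>0$, only the discs $\pm1+\fm$ contribute to the first term, and
\[
D_i=\Lambda_i([\zeta]_\cO)+\Lambda_i([\zeta^{N-1}]_\cO)\ge0.
\]
Finally, $D_0=\frac2q-\frac{q-2}{q(q-1)}=\frac1{q-1}$. Keeping only the term $n=j/N$, we obtain
\[
\Lambda_j(\nu_2)\ge q^{-3/2}q^{-\sigma j}.
\]
As $\sigma<1/2$, the sequence $A$ is not zero.
\qed

\section{An application to Calabi--Yau varieties}\label{sec:app}

Proposition~\ref{prop:unif} allows $p$-adic fields of any ramification. We use this to move the counterexample to varieties over fields of characteristic zero.

\subsection{Preliminaries}

Let $K$ be a finite unramified extension of $\Q_p$, with residue field $k$. For $e$ prime to $p$, put $K(e)=K(p^{1/e})$. Let $Y$ be a smooth projective geometrically connected $K$-variety with a nowhere vanishing form $\omega$ of top degree. The motivic integral of Loeser and Sebag \cite{LS} is
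\[
\int_{Y\otimes K(e)}|\omega|=\sum_C[C]\,\LL^{-\ord_C\omega}\in\cM_k,
\]
where $C$ runs over the connected components of the special fiber of a weak N\'eron model of $Y\otimes K(e)$. It commutes with unramified extensions of $K$, and counting points turns it into $q^{\dim Y}\int_{Y(K(e))}|\omega|$. The \emph{motivic zeta function} of $Y$ is
\[
Z_{Y,\omega}(T)=\sum_{p\nmid e}\Bigl(\int_{Y\otimes K(e)}|\omega|\Bigr)T^e.
\]
Rescaling $\omega$ shifts its poles by an integer. The variety $Y$ is \emph{cohomologically tame} if wild inertia acts trivially on $H^*(Y_{\bar K},\Ql)$.

\subsection{The global monodromy property: the question}

Following \cite{HN2}, one says that $Y$ has the \emph{global monodromy property}, over the completed maximal unramified extension of $K$, if
\[
Z_{Y,\omega}(T)\in\cM_{\bar k}\Bigl[T,\frac1{1-\LL^aT^b}\Bigr]_{(a,b)\in\Sigma}
\]
for a finite set $\Sigma$ with the following property. For each $(a,b)\in\Sigma$, a generator of $I^t$ has an eigenvalue on $H^*(Y_{\bar K},\Ql)$ whose order is the denominator of $a/b$. Here we assume that $Y$ is cohomologically tame. Halle and Nicaise ask which Calabi--Yau varieties have this property.

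\subsection{Hypersurfaces without the global monodromy property}

\begin{thm}\label{thm:CY}
For every prime $p\ge7$ and infinitely many $n$, there are a finite unramified extension $K$ of $\Q_p$ and a smooth hypersurface $Y\subset\PP^n_K$ of degree $n+1$ such that the following hold.
\begin{enumerate}
\item $Y$ is cohomologically tame, and a generator of $I^t$ has no eigenvalue of order $2N$ on $H^*(Y_{\bar K},\Ql)$.
\item $Z_{Y,\omega}(T)$ has a pole with denominator $2N$.
\end{enumerate}
In particular, $Y$ does not have the global monodromy property.
\end{thm}

To make room for the singularity in a Calabi--Yau hypersurface, we add variables. For $m\ge2$, put
\[
\cX_m=\Bigl\{f+\sum_{i=1}^mx_iy_i=p\Bigr\}\subset\A^{2m+3}_{\Z_p}.
\]
The next lemma is a form of Kn\"orrer periodicity.

\begin{lem}\label{lem:kn}
Over $S=W(\overline\F_p)$, the monodromy of $\cX_m$ at the origin is tame and has no eigenvalue of order $2N$.
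\end{lem}

\begin{proof}
Compactify $\cX_m$ to the quadric bundle
\[
\phi\colon\Bigl\{\sum_iX_iY_i+(f-p)X_0^2=0\Bigr\}\longrightarrow\A^3_S.
\]
Above $0\in\A^3_{\overline\F_p}$, its only point that is not smooth over $S$ is the origin of $\cX_m$. The powers of the hyperplane class give a map $\bigoplus_{i=0}^{2m-1}\Ql(-i)[-2i]\to R\phi_*\Ql$. Outside $\cX=\{f=p\}$ the fibers are smooth quadrics of odd dimension, so this map is an isomorphism there. Over $\cX$ the family is constant, with fiber the cone over a split quadric of dimension $2m-2$. The cone of the map is therefore $(\Ql)_{\cX}(-m)[-2m]$.

The vanishing cycle functor commutes with $R\phi_*$ and kills constant sheaves on $\A^3_S$. So, up to shift and Tate twist, $\cX_m$ and $\cX$ have the same vanishing cycles at the origin. Now apply Theorem~\ref{thm:mon}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:CY}}

\emph{Construction.} Let $m$ be large and put $n=2m+3$. Consider the hypersurfaces of degree $n+1$ in $\PP^n_{\overline\F_p}$ with affine equation $f+\sum x_iy_i+G=0$, where $G$ involves only monomials of degrees $n$ and $n+1$. At each point of $\PP^n$ other than the origin, these monomials realize all $1$-jets, so being singular there imposes $n+1$ independent conditions on $G$. Hence a general $G$ gives a hypersurface which is smooth outside the origin. Lift such a $G$, with the same monomials, to $W(k)$ for a finite field $k$. Let $\cY\subset\PP^n_{W(k)}$ be the hypersurface of degree $n+1$ given by
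\[
f+\sum_{i=1}^mx_iy_i+G=p.
\]

By Proposition~\ref{prop:res}, the polynomial $f+\sum x_iy_i-p$ satisfies the hypothesis of Lemma~\ref{lem:det}. The constant $c$ there can be taken independent of $m$, since $x_i$ and $y_i$ are partial derivatives. So for large $m$, the schemes $\cY$ and $\cX_m$ have isomorphic henselizations at the origin. It follows by properness that the origin is the only non-smooth point of $\cY$. Thus the generic fiber $Y$ is smooth. Let $\omega$ generate the relative dualizing sheaf of $\cY$, which is trivial by adjunction.

\emph{Part (1).} The sequence of vanishing cycles exhibits $H^i(Y_{\bar K},\Ql)$ as an extension of a subspace of the vanishing cycles at the origin by a space with trivial inertia action. Wild inertia acts through a finite group, hence semisimply. So (1) follows from Lemma~\ref{lem:kn}.

\emph{Part (2).} We compute $V_e=\int_{Y(K(e))}|\omega|$, using the uniformizer $\pi=p^{1/e}$. The points reducing to the smooth locus contribute a constant independent of $e$. The other points may be replaced by those of $\cX_m$ which reduce to the origin, with the Gelfand--Leray form.

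Put $\theta=q^{1-m}$. The image of the Haar measure on $\fm^{2m}$ under $\sum x_iy_i$ has density
\[
q^{2-2m}\,\frac{1-q^{-m}}{1-\theta}\,\bigl(1-\theta^{\ord b-1}\bigr)
\]
at $b\in\fm$, as one sees by first integrating over the $y_i$. Hence $V_e=c_1-c_2I_e$, where $c_1$ and $c_2\ne0$ do not depend on $e$, and
\[
I_e=\int_{\fm^3}\theta^{\ord(p-f)}.
\]
Since $p=\pi^e$, Proposition~\ref{prop:unif}(2) gives
\[
I_e=\sum_{j<e}a_j\theta^j+\theta^e\Bigl(\sum_{j\ge e}a_j-b_e\Bigr)+\theta^e\kappa(\theta)b_e,
\qquad\kappa(\theta)=\frac{(q-1)\theta}{q-\theta}.
\]
Here $\kappa(\theta)$ is the average of $\theta^{\ord}$ over $\fm$. Therefore $V_e=c_3+c_2\theta^eJ_e$, with $c_3$ independent of $e$ and
\[
J_e=\sum_{i\ge1}a_{e+i}(\theta^i-1)+(1-\kappa(\theta))b_e.
\]
By Proposition~\ref{prop:unif}(1), the sequences $a_j$ and $b_j$ satisfy a common linear recurrence of bounded order from a bounded index on, and then so does $J_e$. Hence $\sum_{p\nmid e}V_eT^e$ is rational, of degree bounded independently of $k$.

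By Theorem~\ref{thm:asy},
\[
J_e=R_-(e)q^{-\sigma_-e}+R(e,\theta)q^{-\sigma e}+O(q^{-\sigma_+e}),
\]
where $R_-$ and $R$ are periodic in $e$, and
\[
R(e,\theta)=\sum_{i\ge1}A(e+i)q^{-\sigma i}(\theta^i-1)+(1-\kappa(\theta))B(e).
\]
If $R(1,q^{1-m})\ne0$, it follows that $\sum_{p\nmid e}V_eT^e$ has a pole of absolute value $q^{m-1+\sigma}$.

Now regard $\theta$ as a variable. Then $R(1,\theta)$ is a rational function with denominator $(1-q^{4-N}\theta^{2N})(q-\theta)$ and with numerator of degree at most $2N+1$. Since $A\ne0$, it has a pole on the circle $|\theta|=q^\sigma$, and so it is not identically zero. Thus, for each $q$, the equation $R(1,q^{1-m})=0$ has at most $2N+1$ solutions $m$.

Take any $2N+2$ large values of $m$, and a finite field $k$ for which all the corresponding hypersurfaces are defined over $W(k)$. Let $q$ run over the cardinalities of the extensions of $k$ of factorial degree. By the pigeonhole principle, one of these values of $m$ satisfies $R(1,q^{1-m})\ne0$ for infinitely many such $q$. By Lemma~\ref{lem:mot}, the number $1-m-\sigma$ is a pole of $Z_{Y,\omega}(T)$. Its denominator is $2N$.
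\qed

\appendix
\renewcommand{\thethm}{\thesection.\arabic{thm}}
\setcounter{thm}{0}

\section{Adding terms of high order}

Both global constructions above use the following standard form of finite determinacy. Let $S$ be a henselian discrete valuation ring. Let $R$ be the henselization of $S[\xi_1,\dots,\xi_n]$ at the origin of the special fiber, with maximal ideal $\fn$. For a polynomial $P$, let $J(P)\subset R$ be the ideal generated by the $\partial P/\partial\xi_i$.

\begin{lem}\label{lem:det}
Let $P,G\in S[\xi]$ satisfy $\fn^c\subset(P)+J(P)$ and $G\in\fn^{2c+2}$, where $c\ge1$. Then there is an $S$-automorphism of $R$ which sends $P+G$ to a unit multiple of $P$.
\end{lem}

\begin{proof}
Put $J=J(P+G)$. By Nakayama's lemma, $(P)+J=(P)+J(P)$. Hence $G=\eta P+G'$ with $\eta\in\fn$ and $G'\in\fn^2J^2$. The polynomial
\[
(P+G)(X)-(1+\eta)P(\xi)\in R[X]
\]
takes the value $G'$ at $X=\xi$, and its partial derivatives there generate $J$. By Tougeron's form of Hensel's lemma \cite[Lemma~5.11]{Artin}, it has a zero $X\equiv\xi\bmod\fn^2J$. The substitution $\xi\mapsto X$ is the required automorphism.
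\end{proof}

\begin{thebibliography}{99}

\bibitem{ACLM} E.~Artal Bartolo, Pi.~Cassou-Nogu\`es, I.~Luengo and A.~Melle Hern\'andez, \emph{Monodromy conjecture for some surface singularities}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem{AGGL} E.~Artal Bartolo, P.~D. Gonz\'alez P\'erez, M.~Gonz\'alez Villa and E.~Le\'on Cardenal, \emph{Denef--Loeser zeta functions of suspensions and L\^e--Yomdin singularities}, arXiv:2604.24523.

\bibitem{Artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{BaV} D.~Bath and W.~Veys, \emph{The strong monodromy conjecture for a class of homogeneous polynomials in three variables}, arXiv:2602.20922.

\bibitem{BoV} B.~Bories and W.~Veys, \emph{Igusa's $p$-adic local zeta function and the monodromy conjecture for non-degenerate surface singularities}, Mem. Amer. Math. Soc. \textbf{242} (2016).

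\bibitem{CGH} R.~Cluckers, J.~Gordon and I.~Halupczok, \emph{Uniform analysis on local fields and applications to orbital integrals}, Trans. Amer. Math. Soc. Ser. B \textbf{5} (2018).

\bibitem{CL} R.~Cluckers and F.~Loeser, \emph{Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. \textbf{171} (2010).

\bibitem{Denef} J.~Denef, \emph{Report on Igusa's local zeta function}, S\'eminaire Bourbaki, Exp.~741, Ast\'erisque \textbf{201--203} (1991).

\bibitem{DH} J.~Denef and K.~Hoornaert, \emph{Newton polyhedra and Igusa's local zeta function}, J. Number Theory \textbf{89} (2001).

\bibitem{DL} J.~Denef and F.~Loeser, \emph{Motivic Igusa zeta functions}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem{Esterov} A.~Esterov, \emph{The monodromy conjecture for high order poles, and norms of residue antiderivatives}, arXiv:2610.22111.

\bibitem{FV} L.~Fonteyne and W.~Veys, \emph{On a generalized monodromy conjecture for curves using differential forms}, arXiv:2602.13109.

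\bibitem{SGA7} A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem{HN1} L.~H. Halle and J.~Nicaise, \emph{Motivic zeta functions of abelian varieties, and the monodromy conjecture}, Adv. Math. \textbf{227} (2011).

\bibitem{HN2} L.~H. Halle and J.~Nicaise, \emph{Motivic zeta functions for degenerations of abelian varieties and Calabi--Yau varieties}, in: Zeta functions in algebra and geometry, Contemp. Math. \textbf{566} (2012).

\bibitem{HN3} L.~H. Halle and J.~Nicaise, \emph{Motivic zeta functions of degenerating Calabi--Yau varieties}, Math. Ann. \textbf{370} (2018).

\bibitem{Illusie} L.~Illusie, \emph{Perversit\'e et variation}, Manuscripta Math. \textbf{112} (2003).

\bibitem{Loeser} F.~Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. \textbf{110} (1988).

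\bibitem{LS} F.~Loeser and J.~Sebag, \emph{Motivic integration on smooth rigid varieties and invariants of degenerations}, Duke Math. J. \textbf{119} (2003).

\bibitem{MM} J.~Mart\'in-Morales, \emph{Monodromy zeta function formula for embedded $\mathbf Q$-resolutions}, Rev. Mat. Iberoam. \textbf{29} (2013).

\bibitem{Nakayama} C.~Nakayama, \emph{Nearby cycles for log smooth families}, Compositio Math. \textbf{112} (1998).

\bibitem{NV} A.~N\'emethi and W.~Veys, \emph{Generalized monodromy conjecture in dimension two}, Geom. Topol. \textbf{16} (2012).

\bibitem{NY} K.~H. Nguyen and T.~Yasuda, \emph{On Igusa's conjectures for weighted homogeneous polynomials with isolated singularities}, arXiv:2610.12222.

\bibitem{Poonen} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

\bibitem{Rodrigues} B.~Rodrigues, \emph{On the monodromy conjecture for curves on normal surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004).

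\end{thebibliography}

\end{document}
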